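\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\U}{\mathrm{U}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\sa}{\mathrm{sa}}

\theoremstyle{plain}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{cora}[thma]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Nonsingular equations over $C^\ast$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
I prove that every nonsingular system of equations with coefficients in a unital $C^\ast$-algebra has a solution in a larger $C^\ast$-algebra. In particular, Brouwer's fixed point theorem and the Gerstenhaber--Rothaus theorem hold over all $C^\ast$-algebras, with no approximation property assumed. For equations which are group words, this contains the Kervaire--Laudenbach conjecture and Howie's conjecture. With coefficients in $\mathcal O_2$, it produces a nuclear $\ast$-homomorphism which is $\mathcal O_\infty$-stable but not strongly $\mathcal O_\infty$-stable, answering a question of Gabe.
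\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Kirchberg's classification of separable, nuclear, $\mathcal O_\infty$-stable $C^\ast$-algebras \cite{Kir00} shows that homotopy problems in sufficiently infinite $C^\ast$-algebras are decided by Kasparov theory. Gabe's proof \cite{Gab24} places the infiniteness on the maps. A $\ast$-homomorphism is \emph{$\mathcal O_\infty$-stable} if its image approximately commutes with a sequence of pairs of isometries with orthogonal ranges, and \emph{strongly $\mathcal O_\infty$-stable} if the sequence can be replaced by a path. His asymptotic uniqueness theorems use the second condition, and he asks whether it follows from the first \cite[Question 4.3]{Gab24}.

This question belongs to the unstable homotopy theory of properly infinite $C^\ast$-algebras, where few tools are available. $K$-theory does not see the difference, and the classical source of unstable information -- the topology of the unitary groups $\U(R)$ -- appears to be out of reach, since a properly infinite $C^\ast$-algebra cannot be approximated by matrices.

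The purpose of this paper is to show that degree theory on $\U(R)$ does apply, over every $C^\ast$-algebra. The resulting theorem answers Gabe's question, and it has consequences well outside classification.

\subsection*{The main results -- equations}

Let $B$ be a unital $C^\ast$-algebra, let $F$ be the free group on a family $(u_i)$ of generators, and let
\[
P = B \ast C^\ast(F)
\]
be the unital full free product. An element of $P$ is a norm limit of noncommutative $\ast$-polynomials in the unitary unknowns $u_i$ with coefficients in $B$, and it can be evaluated at any family of unitaries in a $C^\ast$-algebra containing $B$ unitally.

Given unitaries $W_j \in P$, say that the system $(W_j = 1)_j$ is \emph{solvable over $B$} if there are a $C^\ast$-algebra $D$ containing $B$ unitally, and unitaries in $D$ at which every $W_j$ evaluates to $1$. Say that the system is \emph{nonsingular} if each $W_j$ is homotopic, in the unitary group of $P$, to a word $w_j \in F$, and the images of the $w_j$ in the abelianisation of $F$ are linearly independent. Thus a nonsingular equation in one unknown is one of the form
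\[
u^d e^{ih_1(u)} \cdots e^{ih_n(u)} = 1,
\]
where $d \neq 0$ and $h_1,\dots,h_n \in P$ are arbitrary self-adjoint elements.

\begin{thma}[Nonsingular equations]\label{t:main}
Every nonsingular system of equations over a unital $C^\ast$-algebra $B$ is solvable over $B$.
\end{thma}

For $B = M_R(\mathbb C)$ and finitely many equations this is the degree argument of Gerstenhaber and Rothaus \cite{GR62}. By lifting coefficients, that argument extends to $C^\ast$-algebras which embed into a quotient $\prod_n M_{R_n}(\mathbb C)/\bigoplus_n M_{R_n}(\mathbb C)$. The point of Theorem \ref{t:main} is that nothing of this kind is assumed. It applies to the Toeplitz algebra, to the Cuntz algebras, to the Calkin algebra, and to every von Neumann algebra.

The case where each $w_j$ is a generator already gives a fixed point theorem. Let $C_m$ be the universal unital $C^\ast$-algebra generated by $m$ contractions.

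\begin{thma}[Brouwer's theorem with coefficients]\label{t:Brouwer}
Let $B$ be a unital $C^\ast$-algebra and let $f_1,\dots,f_m \in B \ast C_m$ be contractions. Then there are a $C^\ast$-algebra $D$ containing $B$ unitally, and contractions $z_1,\dots,z_m \in D$, such that
\[
z_j = f_j(z_1,\dots,z_m), \qquad j=1,\dots,m.
\]
\end{thma}

The usual fixed point theorems do not apply here, since polynomials are not weakly continuous and the unit ball is not compact in the stronger topologies. In fact, the unit ball of any infinite dimensional Banach space has a Lipschitz self-map with no approximate fixed points \cite{LiS85}. Remark \ref{r:B(H)} shows how differently polynomial maps behave.

\subsection*{The main results -- groups}

Let $\Gamma$ be a group. A system of equations $W_j = 1$ with $W_j \in \Gamma \ast F$ is \emph{solvable over $\Gamma$} if it has a solution in a group containing $\Gamma$. The \emph{content} of $W_j$ is its image in $F$ when all coefficients are deleted, and the system is \emph{nonsingular} if the contents are linearly independent in the abelianisation of $F$. The Kervaire--Laudenbach conjecture predicts that a single nonsingular equation in one unknown is solvable over every group, and Howie's conjecture \cite{How81} predicts the same for systems.

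\begin{cora}\label{c:groups}
Let $\Gamma$ be any group.
\begin{itemize}
\item[$(a)$] Every nonsingular system of equations is solvable over $\Gamma$.
\item[$(b)$] Every single equation with non-trivial content is solvable over $\Gamma$.
\end{itemize}
In particular, if $\Gamma$ is non-trivial then $\Gamma \ast \mathbb Z$ is not the normal closure of one element.
\end{cora}

Part $(a)$ was proved for finite groups by Gerstenhaber and Rothaus \cite{GR62}, for locally indicable groups by Howie \cite{How81}, and for hyperlinear groups by an observation of Pestov \cite{Pes08}. Klyachko \cite{Kly93} treated a single equation of exponent sum $\pm 1$ over a torsion free group. Part $(b)$ was conjectured by Klyachko and Thom \cite{KT17} and proved for hyperlinear groups by Nitsche and Thom \cite{NT22}, whose covering argument I use to deduce $(b)$ from $(a)$.\footnote{A knot-theoretic proof of the last sentence of Corollary \ref{c:groups} has been announced by Kawauchi. I do not use it, and I make no claim of priority for the group-theoretic statements over this or other recent preprints.}

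Theorem \ref{t:main} does not follow from Corollary \ref{c:groups}. A solution in an abstract overgroup of the unitary group of $B$ need not respect the linear structure of $B$, and the equations behind Theorems \ref{t:Brouwer} and \ref{t:Gabe} are not group words.

\subsection*{The main results -- $\mathcal O_\infty$-stable maps}

Let $\widetilde{\mathbb N}$ denote the one-point compactification of $\mathbb N$.

\begin{thma}\label{t:Gabe}
There are a separable, unital $C^\ast$-algebra $B$ and a unital $\ast$-homomorphism $C(\widetilde{\mathbb N}) \to B$ which is $\mathcal O_\infty$-stable but not strongly $\mathcal O_\infty$-stable.
\end{thma}

This map is nuclear since its domain is commutative. It shows that the word ``strongly'' cannot be removed from the ideal-related uniqueness theorem \cite[Theorem F]{Gab24}, see Remark \ref{r:sharp}.

Gabe proved that no such map could exist if all properly infinite, unital $C^\ast$-algebras were $K_1$-injective \cite[Section 9]{Gab24}, a question studied by Blanchard, Rohde and R{\o}rdam \cite{BRR08}. Szab\'o \cite{Sza26} established $K_1$-injectivity for the algebras needed for uniqueness in $KK$-theory, and a counterexample in general was given very recently in \cite{Pre26}. I do not use that counterexample: the homotopy obstruction needed here, Proposition \ref{p:projections}, follows from Theorem \ref{t:main} in a few lines.

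\subsection*{The strategy}

The proof of Theorem \ref{t:main} has three steps.

First, an unsolvable system has a certificate: some element of $B$ of norm one is close to a finite sum $\sum_l x_l(W_{j_l}-1)y_l$. To refute it, one only has to solve the equations approximately on finitely many vectors $y_l\xi$. These vectors depend on the unknowns.

Second, I let the unknowns differ from the identity only on a finite dimensional subspace, and \emph{this subspace is also an unknown}. It is required to contain the finitely many vectors which matter, and the compressed equations are required to hold on it. This is a Galerkin scheme with a moving subspace. The subspace is never asked to be almost invariant under $B$, which is why no approximation property is needed.

Third, I count solutions by continuation, in the manner of Leray and Schauder \cite{LeS34}. The Grassmannian of subspaces is not compact. However, once finitely many matrix coefficients are frozen, the equation for the subspace is linear, and solving it leaves a finite dimensional problem on the set where a certain operator is invertible. A small forcing term keeps the solutions away from the boundary of this set. The number of solutions is then the degree computed by Gerstenhaber and Rothaus.

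\subsection*{Notation}

Free products of $C^\ast$-algebras are full and unital. Write $M_R = M_R(\mathbb C)$, and $M_R^\sa$ for its self-adjoint part. The free group on $u_1,\dots,u_m$ is $F_m$, and $\mathbb N_0 = \mathbb N\cup\{0\}$.

\section{Degrees and Euler numbers}

This section records the two classical facts from topology which will be used.

For $w_1,\dots,w_m \in F_m$, let $M\in M_m(\mathbb Z)$ be the \emph{exponent matrix}, whose $(j,i)$ entry is the exponent sum of $u_i$ in $w_j$.

\begin{proposition}[Gerstenhaber--Rothaus \cite{GR62}]\label{p:GR}
For every $R \in \mathbb N$, the map $\U(R)^m \to \U(R)^m$ given by $g \mapsto (w_1(g),\dots,w_m(g))$ has degree $(\det M)^R$.
\end{proposition}

Indeed, the rational cohomology of $\U(R)$ is an exterior algebra on $R$ primitive generators, and the word map acts through $M$ on the span of the $m$ copies of each generator.

Let $s$ be a continuous section of an oriented real vector bundle of rank $n$ over an oriented $n$-manifold without boundary, and suppose that the zero set of $s$ is compact. Choose a compact neighbourhood $C$ of the zero set, and a smooth section which is transverse to zero and sufficiently close to $s$ on $C$. The signed number of its zeros in $C$ is independent of the choices, and is called the \emph{Euler number} of $s$; see \cite[Chapter 5]{Hir76}. It only depends on $s$ near the zero set, and it vanishes if $s$ has no zeros. For a trivial bundle it is the Brouwer degree at $0$.

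\begin{lemma}\label{l:Euler}
Let $G$ be a compact, connected Lie group acting smoothly on an oriented manifold $Y$ without boundary, and linearly on a real vector space $Z$ with $\dim Z = \dim Y - \dim G$. Let $O \subseteq [0,1]\times Y$ be an open, invariant set on which $G$ acts freely, and let $s\colon O \to Z$ be a continuous, equivariant map with compact zero set.

For $\tau = 0,1$ let $O_\tau = O\cap(\{\tau\}\times Y)$. Then the sections induced by $s$ of the bundles $O_\tau\times_G Z \to O_\tau/G$ have the same Euler number.
\end{lemma}

\begin{proof}
As $G$ is compact and acts freely, $O/G$ is a manifold of dimension $\dim Z+1$ with boundary $O_0/G \sqcup O_1/G$. As $G$ is connected, this manifold and the bundle $O\times_G Z$ are oriented, once orientations of $G$ and $Z$ are fixed. Choose a compact neighbourhood $C$ of the zero set of the induced section. Approximate the section near $C$ by a smooth one which is transverse to zero, also along the boundary of $O/G$, and which has no zeros on the topological frontier of $C$. Its zeros in $C$ form a compact, oriented $1$-manifold, and the signed count of the boundary points is the difference of the two Euler numbers.
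\end{proof}

\section{Finite rank perturbations and the key proposition}\label{s:key}

Throughout this section, fix a non-zero unital $C^\ast$-algebra $B$ and $m \in \mathbb N$. Let $P = B\ast C^\ast(F_m)$, and let $P_0 \subseteq P$ be the dense $\ast$-subalgebra generated by $B$ and $u_1,\dots,u_m$. Let $\kappa\colon P \to B$ be the $\ast$-homomorphism which is the identity on $B$ and sends each $u_i$ to $1$.

Represent $B$ faithfully and unitally on an infinite dimensional Hilbert space $H_0$, and let $B$ act diagonally on $H = H_0\otimes \ell^2(\mathbb N_0)$. Identify $H_0$ with $H_0\otimes\delta_0$, and fix a unit vector $\xi \in H_0$.

\subsection{Finite rank perturbations}

Given an isometry $V \colon \mathbb C^R \to H$ and $g = (g_1,\dots,g_m) \in \U(R)^m$, let $\pi_{V,g}$ be the representation of $P$ on $H$ which extends the representation of $B$ and satisfies
\begin{equation}\label{eq:pi}
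\pi_{V,g}(u_i^{\pm1}) = 1 + V(g_i^{\pm1}-1)V^\ast.
\end{equation}
Note that
\begin{equation}\label{eq:word}
\pi_{V,g}(w)V = V w(g), \qquad w \in F_m.
\end{equation}

For a finite set $E \subseteq B$, let $\mathcal M_E = (M_R\oplus\mathbb C^R)^E$. For any linear map $V\colon \mathbb C^R \to H$, define its \emph{moments}
\[
\mathfrak m(V) = (V^\ast aV,\, V^\ast a\xi)_{a\in E} \in \mathcal M_E.
\]
The group $G = \U(R)$ acts on $M_R$ and on $\U(R)^m$ by conjugation, on $\mathbb C^R$ by multiplication, and hence on $\mathcal M_E$. With these actions $\mathfrak m(V\gamma^\ast) = \gamma\cdot\mathfrak m(V)$ for $\gamma\in G$.

The following lemma says that, once finitely many moments are known, the vector $\pi_{V,g}(x)\xi$ is an affine function of $V$.

\begin{lemma}\label{l:moments}
Let $S\subseteq P_0$ be finite and let $R \in \mathbb N$. There are a finite set $E \subseteq B$ and continuous, $G$-equivariant maps
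\[
k_x \colon \mathcal M_E\times \U(R)^m \to M_R, \qquad l_{x,a}\colon \mathcal M_E\times \U(R)^m \to \mathbb C^R
\]
for $x \in S$ and $a\in E$, such that
\begin{align}
V^\ast\pi_{V,g}(x)V &= k_x(\mathfrak m(V),g), \label{eq:k}\\
\pi_{V,g}(x)\xi &= \kappa(x)\xi + \sum_{a\in E} aV l_{x,a}(\mathfrak m(V),g) \label{eq:l}
\end{align}
for every isometry $V\colon\mathbb C^R\to H$ and every $g\in\U(R)^m$.
\end{lemma}

\begin{proof}
By linearity we may assume that every $x \in S$ is a monomial $b_0u_{i_1}^{\pm1}b_1\cdots u_{i_n}^{\pm1}b_n$ with $b_0,\dots,b_n\in B$. Let $E$ consist of all products of consecutive coefficients of these monomials. In particular $\kappa(x)\in E$. Expanding by \eqref{eq:pi}, the operator $\pi_{V,g}(x)-\kappa(x)$ is a finite sum of terms
\[
a_0 V n_1 (V^\ast a_1V)n_2\cdots (V^\ast a_{r-1}V)n_rV^\ast a_r,
\]
where $r\geq1$, each $a_s \in E$, and each $n_s$ is of the form $g_i^{\pm1}-1$. Compress $\pi_{V,g}(x)$ by $V$, respectively apply it to $\xi$, and replace every $V^\ast aV$ and $V^\ast a\xi$ by the corresponding coordinate of $\mathcal M_E$. This defines $k_x$ and $l_{x,a}$. They are sums of products of matrices, followed by a vector in the second case, so they are continuous and equivariant.
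\end{proof}

\subsection{A forcing term}

The inverse of an operator becomes large when the operator approaches the non-invertible ones, but the solution of an equation with a given right hand side may stay bounded. The next lemma repairs this with an arbitrarily small change of the right hand side. It replaces the compactness assumption in the Leray--Schauder method.

\begin{lemma}\label{l:forcing}
Let $\Omega$ be a separable, metrisable space with an action of a compact group $G$. Let $\mathcal H_0$ be a Hilbert space, and let $p\mapsto T_p$ be a norm-continuous map from $\Omega$ to the invertible operators on $\mathcal H_0$, such that $p\mapsto\|T_p^{-1}\zeta\|$ is $G$-invariant for each $\zeta\in\mathcal H_0$. Let $T_p$ act diagonally on $\mathcal H_0\otimes\ell^2(\mathbb N)$.

For every $\epsilon>0$ there is a continuous, $G$-invariant map $e\colon\Omega\to\mathcal H_0\otimes\ell^2(\mathbb N)$ such that
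\begin{itemize}
\item[$(a)$] $\|e(p)\|\leq\epsilon$ for all $p$;
\item[$(b)$] $e(p) = 0$ if $\|T_p^{-1}\|\leq2$;
\item[$(c)$] $\|T_p^{-1}e(p)\|\geq\frac\epsilon2\|T_p^{-1}\|$ if $\|T_p^{-1}\|\geq3$.
\end{itemize}
\end{lemma}

\begin{proof}
For unit vectors $\zeta\in\mathcal H_0$, the sets
\[
\Omega_\zeta = \{p \in\Omega : \|T_p^{-1}\zeta\|>\tfrac12\|T_p^{-1}\|\}
\]
are open and invariant, and they cover $\Omega$. As $\Omega/G$ is separable and metrisable, there are unit vectors $(\zeta_n)_{n\in\mathbb N}$ and a locally finite partition of unity $(\chi_n)_{n\in\mathbb N}$ consisting of invariant functions, with $\chi_n$ supported in $\Omega_{\zeta_n}$. Choose a continuous function $\theta\colon[0,\infty)\to[0,1]$ which is $0$ on $[0,2]$ and $1$ on $[3,\infty)$, and let
\[
e(p) = \epsilon\,\theta(\|T_p^{-1}\|)\sum_{n\in\mathbb N}\chi_n(p)^{1/2}\,\zeta_n\otimes\delta_n.
\]
This is continuous and invariant, and $(a)$ and $(b)$ are clear. If $\|T_p^{-1}\|\geq3$ then
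\[
\|T_p^{-1}e(p)\|^2 = \epsilon^2\sum_n\chi_n(p)\|T_p^{-1}\zeta_n\|^2\geq\frac{\epsilon^2}4\|T_p^{-1}\|^2.\qedhere
\]
\end{proof}

\subsection{The key proposition}

\begin{proposition}\label{p:key}
Let $w_1,\dots,w_m\in F_m$ have an exponent matrix $M$ with $\det M\neq0$. Let $h_{j,s}\in P_0$ be self-adjoint for $1\leq j\leq m$ and $1\leq s\leq n$, let $x_1,\dots,x_R\in P_0$, and let $\epsilon>0$. Then there are an isometry $V\colon\mathbb C^R\to H$ and $g\in\U(R)^m$ such that, with $\pi = \pi_{V,g}$,
\begin{itemize}
\item[$(a)$] $w_j(g)\,e^{iV^\ast\pi(h_{j,1})V}\cdots e^{iV^\ast\pi(h_{j,n})V} = 1$ for $j=1,\dots,m$;
\item[$(b)$] $\|(1-VV^\ast)\pi(x_r)\xi\|\leq\epsilon$ for $r=1,\dots,R$.
\end{itemize}
\end{proposition}

Note that the dimension of the range of $V$ is exactly the number of vectors in $(b)$.

\begin{proof}
Apply Lemma \ref{l:moments} to the set of all $x_r$ and $h_{j,s}$, and write $\mathcal M = \mathcal M_E$. Let $k_{j,s}$ be the self-adjoint part of $k_{h_{j,s}}$. It is equivariant, and it still satisfies \eqref{eq:k} since $h_{j,s}$ is self-adjoint. For $a \in E$, let $L_a(\mu,g)\in M_R$ be the matrix whose $r$'th column is $l_{x_r,a}(\mu,g)$. Then
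\begin{equation}\label{eq:Lequiv}
L_a(\gamma\cdot\mu,\gamma\cdot g) = \gamma L_a(\mu,g), \qquad \gamma\in G = \U(R).
\end{equation}

Let $\mathcal H_0 = \Hom(\mathbb C^R,H_0)$ and $\mathcal H = \Hom(\mathbb C^R,H) = \mathcal H_0\otimes\ell^2(\mathbb N_0)$, with the Hilbert--Schmidt norm $\|\cdot\|_2$. Let $\eta\in\mathcal H_0$ have columns $\kappa(x_1)\xi,\dots,\kappa(x_R)\xi$. By \eqref{eq:l}, for every isometry $V$ the element
\begin{equation}\label{eq:columns}
\eta + \sum_{a\in E}aVL_a(\mathfrak m(V),g) \in \mathcal H
\end{equation}
has columns $\pi_{V,g}(x_1)\xi,\dots,\pi_{V,g}(x_R)\xi$. So $(b)$ holds if \eqref{eq:columns} is within $\epsilon$ of $Vc$ for some $c\in M_R$. Finally, fix an isometry $V_0\in\mathcal H_0$.

\emph{Step 1: Solving for $V$.} Let $Y = M_R\times\mathcal M\times\U(R)^m$, with the action
\[
\gamma\cdot(c,\mu,g) = (\gamma c,\gamma\cdot\mu,\gamma\cdot g).
\]
Here $G$ acts on the first coordinate by left multiplication, not by conjugation. For $p = (\tau,c,\mu,g)\in[0,1]\times Y$, define a bounded linear operator $T_p$ on $\mathcal H$ by
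\[
T_p(V) = Vc - \tau\sum_{a\in E}aVL_a(\mu,g).
\]
It depends norm-continuously on $p$, and it is the diagonal amplification of its restriction to $\mathcal H_0$. By \eqref{eq:Lequiv} we have $T_{\gamma\cdot p}(V\gamma^\ast) = T_p(V)$. Hence
\[
\Omega = \{p\in[0,1]\times Y : T_p\text{ is invertible}\}
\]
is open and invariant, and $T_{\gamma\cdot p}^{-1}(\zeta) = T_p^{-1}(\zeta)\gamma^\ast$ for $p\in\Omega$ and $\zeta \in \mathcal H$. Let $e\colon\Omega\to\mathcal H\ominus\mathcal H_0$ be given by Lemma \ref{l:forcing}, and define
\begin{equation}\label{eq:Vp}
V_p = T_p^{-1}\big((1-\tau)V_0+\tau\eta+e(p)\big), \qquad p\in\Omega.
\end{equation}
Then $p\mapsto V_p$ is continuous and $V_{\gamma\cdot p} = V_p\gamma^\ast$. Also define
\[
\Phi_j(p) = w_j(g)\,e^{i\tau k_{j,1}(\mu,g)}\cdots e^{i\tau k_{j,n}(\mu,g)}\in\U(R),
\]
so that $\Phi_j(\gamma\cdot p) = \gamma\Phi_j(p)\gamma^\ast$. Let $\Sigma$ be the set of $p = (\tau,c,\mu,g)\in\Omega$ for which
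\begin{equation}\label{eq:system}
V_p^\ast V_p = 1, \qquad \mathfrak m(V_p) = \mu, \qquad \Phi_1(p) = \dots = \Phi_m(p) = 1.
\end{equation}

Suppose that $p\in\Sigma$ has $\tau = 1$. Then $V = V_p$ is an isometry, and $(a)$ follows from \eqref{eq:k} and \eqref{eq:system}. By \eqref{eq:Vp}, the element \eqref{eq:columns} equals $Vc-e(p)$, which gives $(b)$. It therefore suffices to show that $\Sigma$ contains a point with $\tau=1$.

\emph{Step 2: $\Sigma$ is compact.} Let $p\in\Sigma$. As $V_p$ is an isometry, $\mu = \mathfrak m(V_p)$ lies in a bounded set which is independent of $p$. Hence so do the matrices $L_a(\mu,g)$, and so does
\[
c = V_p^\ast\Big((1-\tau)V_0+\tau\eta+e(p)+\tau\sum_{a\in E}aV_pL_a(\mu,g)\Big).
\]
The operator $T_p^{-1}$ preserves $\mathcal H_0$ and its orthogonal complement. Since $V_0,\eta\in\mathcal H_0$ and $e(p)\perp\mathcal H_0$, we get
\[
\|T_p^{-1}e(p)\|_2\leq\|V_p\|_2 = \sqrt R.
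\]
By Lemma \ref{l:forcing}$(c)$,
\begin{equation}\label{eq:inversebound}
\|T_p^{-1}\|\leq\max\{3,\,2\sqrt R/\epsilon\}.
\end{equation}
Thus every sequence in $\Sigma$ has a subsequence converging to some $p\in[0,1]\times Y$. A norm limit of invertible operators with uniformly bounded inverses is invertible, so $p\in\Omega$ by \eqref{eq:inversebound}. The conditions \eqref{eq:system} are closed in $\Omega$, so $p\in\Sigma$.

\emph{Step 3: $\Sigma$ as a zero set.} Let
\[
O = \{p\in\Omega : \|V_p^\ast V_p-1\|<1\text{ and }\|\Phi_j(p)-1\|<2\text{ for all }j\}.
\]
This is an open, invariant set containing $\Sigma$. The action on $O$ is free: if $\gamma\cdot p = p$ then $V_p\gamma^\ast = V_p$, and $V_p$ is injective, so $\gamma = 1$. Let $Z = M_R^\sa\oplus\mathcal M\oplus(M_R^\sa)^m$, and use the principal logarithm to define $s\colon O\to Z$ by
\[
s(p) = \big(V_p^\ast V_p-1,\ \mu-\mathfrak m(V_p),\ (-i\log\Phi_j(p))_{j=1}^m\big).
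\]
The map $s$ is continuous and equivariant, and its zero set is $\Sigma$. The real dimensions are
\[
\dim Y = 2R^2+\dim\mathcal M+mR^2, \quad \dim Z = R^2+\dim\mathcal M+mR^2, \quad \dim G = R^2.
\]
So Lemma \ref{l:Euler} applies, and it remains to show that the Euler number at $\tau = 0$ is non-zero.

\emph{Step 4: The count at $\tau = 0$.} Here $T_p(V) = Vc$, so $p\in\Omega$ exactly when $c$ is invertible, and $\|T_p^{-1}\| = \|c^{-1}\|$. If $p\in\Sigma$, then $V_pc = V_0+e(p)$ with $V_p$ an isometry. Since $V_0$ and $e(p)$ have orthogonal ranges,
\[
c^\ast c = 1+e(p)^\ast e(p)\geq1.
\]
Hence all zeros lie in the open, invariant set where $\|c^{-1}\|<2$. On this set $e(p) = 0$ by Lemma \ref{l:forcing}$(b)$, and so $V_p = V_0c^{-1}$.

By polar decomposition, each orbit in the part of $Y$ where $c$ is invertible contains exactly one point with $c$ positive. This identifies the quotient with the connected manifold
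\[
\{c\in M_R^\sa : c\text{ is positive and invertible}\}\times\mathcal M\times\U(R)^m,
\]
and it trivialises the bundle. In these coordinates, near its zero set, the section is
\[
(c,\mu,g)\mapsto\big(c^{-2}-1,\ \mu-\mathfrak m(V_0c^{-1}),\ (-i\log w_j(g))_{j=1}^m\big).
\]
The first two components do not involve $g$. They have the single zero $(c,\mu) = (1,\mathfrak m(V_0))$, where their derivative is triangular with invertible diagonal blocks, so their degree is $\pm1$. The last component only involves $g$, and its degree at $0$ is, up to a choice of orientation, the degree of the word map. By Proposition \ref{p:GR}, the Euler number is $\pm(\det M)^R\neq0$.
\end{proof}

\section{Proofs of Theorems \ref{t:main} and \ref{t:Brouwer} and Corollary \ref{c:groups}}

\subsection{Equations over $C^\ast$-algebras}

The key proposition gives approximate solutions on any prescribed finite set of vectors of the form $\pi(y)\xi$.

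\begin{lemma}\label{l:vectors}
In the setting of Section \ref{s:key}, let $w_j$ and $h_{j,s}$ be as in Proposition \ref{p:key}, and put $W_j = w_je^{ih_{j,1}}\cdots e^{ih_{j,n}}$. For every finite set $S\subseteq P_0$ there is a sequence $(\pi_k)_{k\in\mathbb N}$ of representations of $P$ on $H$, each extending the given representation of $B$, such that
\[
\lim_{k\to\infty}\|\pi_k((W_j-1)y)\xi\| = 0, \qquad y\in S,\quad j=1,\dots,m.
\]
\end{lemma}

\begin{proof}
We may assume that $S$ is non-empty. Let $x_1,x_2,\dots\in P_0$ list all elements $hy$, where $y\in S$ and $h$ is a possibly empty product of the $h_{j,s}$. Apply Proposition \ref{p:key} to $x_1,\dots,x_k$ and $\epsilon = 1/k$ to obtain $V_k$, $g^{(k)}$, and $\pi_k = \pi_{V_k,g^{(k)}}$. For sequences of vectors, write $\approx$ if the norm of the difference tends to zero as $k\to\infty$.

Let $N\subseteq P$ be the closed linear span of the $x_r$. It contains $S$, and it is invariant under left multiplication by the unital $C^\ast$-algebra generated by the $h_{j,s}$. Put $\alpha_k(x) = V_k^\ast\pi_k(x)\xi$. Part $(b)$ of the proposition and contractivity of the $\pi_k$ give
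\begin{equation}\label{eq:inrange}
\pi_k(x)\xi\approx V_k\alpha_k(x), \qquad x\in N.
\end{equation}
Let $h$ be one of the $h_{j,s}$, and write $h^{(k)} = V_k^\ast\pi_k(h)V_k$. Applying $V_k^\ast\pi_k(h)$ to \eqref{eq:inrange} gives $\alpha_k(hx)\approx h^{(k)}\alpha_k(x)$ for $x\in N$. By induction the same holds for powers of $h$. Since $\|h^{(k)}\|\leq\|h\|$, the exponential series converge uniformly in $k$, and so
\begin{equation}\label{eq:exp}
\alpha_k(e^{ih}x)\approx e^{ih^{(k)}}\alpha_k(x), \qquad x\in N.
\end{equation}
For $y\in S$, combining \eqref{eq:inrange}, \eqref{eq:exp} and \eqref{eq:word} yields
\begin{align*}
\pi_k(W_jy)\xi &\approx \pi_k(w_j)V_k\,\alpha_k(e^{ih_{j,1}}\cdots e^{ih_{j,n}}y)\\
&\approx V_k\,w_j(g^{(k)})\,e^{ih_{j,1}^{(k)}}\cdots e^{ih_{j,n}^{(k)}}\alpha_k(y).
\end{align*}
By part $(a)$ of the proposition the last vector equals $V_k\alpha_k(y)$, and $V_k\alpha_k(y)\approx\pi_k(y)\xi$.
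\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $I$ be the closed, two-sided ideal in $P = B\ast C^\ast(F)$ generated by all $W_j-1$. It suffices to show that $B\cap I = 0$, for then the images of the generators solve the system in $D = P/I$.

Suppose that $b\in B\cap I$ has norm one. There are finitely many $x_l,y_l\in P$ and indices $j_l$ such that
\begin{equation}\label{eq:certificate}
\Big\|b-\sum_lx_l(W_{j_l}-1)y_l\Big\|<\frac12.
\end{equation}
Discard the equations which do not appear here. As $w_j^\ast W_j$ is homotopic to $1$, we may write $W_j = w_je^{ih_{j,1}}\cdots e^{ih_{j,n}}$ with $h_{j,s}\in P$ self-adjoint, and with the same $n$ for all the remaining $j$. The inequality \eqref{eq:certificate} survives small perturbations of the $x_l$, $y_l$ and $h_{j,s}$. So we may assume that these elements, and the $w_j$, lie in the $\ast$-algebra generated by $B$ and finitely many generators $u_1,\dots,u_m$. Sending the other generators to $1$, we may assume that $F = F_m$.

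The exponent vectors of the remaining $w_j$ are linearly independent, so they can be completed to a basis of $\mathbb Q^m$ by standard basis vectors. Add the corresponding equations $u_i = 1$, with all exponents $h_{j,s}$ equal to zero. We now have $m$ equations with $\det M\neq0$.

Choose $H_0$ as in Section \ref{s:key}, and a unit vector $\xi\in H_0$ with $\|b\xi\|>1/2$. Let $(\pi_k)$ be given by Lemma \ref{l:vectors} for the set of all $y_l$. Then \eqref{eq:certificate} implies
\[
\|b\xi\|\leq\frac12+\sum_l\|x_l\|\,\|\pi_k((W_{j_l}-1)y_l)\xi\| \xrightarrow{k\to\infty}\frac12,
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Brouwer}]
Choose a continuous function $\ell\colon\mathbb T\to[-1,1]$ with $\ell(e^{it}) = t$ for $|t|\leq1$. For an element $x$ of a unital $C^\ast$-algebra let $\rho(x) = x\max(1,|x|)^{-1}$. This is a contraction, and $\rho(x) = x$ if $x$ is a contraction.

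Take unitary unknowns $u_1,v_1,\dots,u_m,v_m$, and define contractions
\[
z_j = \rho\big(\ell(u_j)+i\ell(v_j)\big), \qquad y_j = f_j(z_1,\dots,z_m)
\]
in $B\ast C^\ast(F_{2m})$. The system
\[
u_je^{-i\operatorname{Re}y_j} = 1, \qquad v_je^{-i\operatorname{Im}y_j} = 1, \qquad j=1,\dots,m,
\]
is nonsingular, so it is solvable over $B$ by Theorem \ref{t:main}. At a solution, $\ell(u_j) = \operatorname{Re}y_j$ and $\ell(v_j) = \operatorname{Im}y_j$. Hence $z_j = \rho(y_j) = y_j$.
\end{proof}

\begin{remark}\label{r:B(H)}
The passage to a larger $C^\ast$-algebra is necessary: the generator of $C(\mathbb T)$ has no square root in $C(\mathbb T)$. On Hilbert space, however, one obtains approximate solutions without enlarging the space.

Suppose that $K$ is a separable Hilbert space, that $B\subseteq\mathcal B(K)$ is a separable, unital $C^\ast$-subalgebra containing no non-zero compact operators, and that $f\in B\ast C_1$ is a contraction. Take a fixed point $z$ in a separable $C^\ast$-algebra $D\supseteq B$, and a faithful, unital representation $\sigma$ of $D$ on $K$ with infinite multiplicity. By Voiculescu's theorem \cite{Voi76} there are unitaries $v_k$ on $K$ with $v_k\sigma(b)v_k^\ast\to b$ for all $b\in B$. The contractions $z_k = v_k\sigma(z)v_k^\ast$ then satisfy $\|z_k-f(z_k)\|\to0$.
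\end{remark}

\subsection{Equations over groups}

\begin{proof}[Proof of Corollary \ref{c:groups}]
$(a)$: Embed $\Gamma$ in the unitary group of $B = \mathcal B(\ell^2(\Gamma))$ by the regular representation. This unitary group is path-connected, so each $W_j\in\Gamma\ast F$ is homotopic to its content in the unitary group of $B\ast C^\ast(F)$. By Theorem \ref{t:main}, the system has a solution in the unitary group of a $C^\ast$-algebra containing $B$, and this group contains $\Gamma$.

$(b)$: This is the argument of \cite{NT22}. We may assume that $F$ is finitely generated. Write the content of $W$ as $r^k$, where $k\geq1$ and $r \neq 1$ is not a proper power, and let $Q = F/\langle\!\langle r\rangle\!\rangle$. Introduce an unknown $z_{i,q}$ for each edge $q\to q\bar u_i$ of the Cayley graph of $Q$. For $q\in Q$, follow the closed path from $q$ spelled by the unknowns in $W$, and replace each letter $u_i^{\pm1}$ by the corresponding power of the unknown attached to the edge being crossed. Leave the coefficients as they are, and call the resulting word $W_q$.

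The exponent vector of $W_q$ is $k$ times the cellular boundary of the $2$-cell at $q$ in the universal cover of the presentation complex of $Q$. Since $r$ is not a proper power, this complex is aspherical by Lyndon's identity theorem \cite{Lyn50}. So these boundaries are linearly independent, and by $(a)$ the system $(W_q = 1)_{q\in Q}$ has a solution $(z_{i,q})$ in a group $\Lambda\supseteq\Gamma$.

Let $Q$ act on $\Lambda^Q$ by $(q\cdot f)(q') = f(q'q)$, and embed $\Gamma$ in $\Lambda^Q\rtimes Q$ as the constant functions. At the elements $u_i = ((z_{i,q})_q,\bar u_i)$, the word $W$ takes the value $((W_q(z))_q,1) = 1$.

For the last statement, suppose that $W$ normally generates $\Gamma\ast\mathbb Z$. Its exponent sum is then $\pm1$, so by $(a)$ the group $\Gamma$ embeds in the trivial group $(\Gamma\ast\mathbb Z)/\langle\!\langle W\rangle\!\rangle$.
\end{proof}

\section{$\mathcal O_\infty$-stable $\ast$-homomorphisms}

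\subsection{A homotopy obstruction}

Let $s_1,s_2$ be the standard generators of $\mathcal O_2$, and let $u$ be the generator of $C^\ast(\mathbb Z)$.

\begin{proposition}\label{p:projections}
The projections $p = s_1s_1^\ast$ and $upu^\ast$ are not homotopic in $P = \mathcal O_2\ast C^\ast(\mathbb Z)$.
\end{proposition}

\begin{proof}
Otherwise there is a unitary $v\in P$, homotopic to $1$, such that $vu$ commutes with $p$. Then $vu = s_1xs_1^\ast+s_2ys_2^\ast$ for unitaries $x,y\in P$. By the Whitehead lemma, followed by a scalar rotation in the second corner, $u$ is homotopic to
\[
W = s_1xys_1^\ast-s_2s_2^\ast.
\]
So the equation $W = 1$ is nonsingular. But $s_2^\ast Ws_2 = -1$, so it is not solvable over $\mathcal O_2$. This contradicts Theorem \ref{t:main}.
\end{proof}

\begin{remark}
The same argument shows that $u$ is not homotopic to $s_1us_1^\ast-s_2s_2^\ast$, although the two unitaries have the same class in $K_1$. So homotopy cannot be replaced by equality in $K_1$ in the definition of nonsingularity. This also gives another proof of the result of \cite{Pre26} that properly infinite $C^\ast$-algebras need not be $K_1$-injective.
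\end{remark}

For a unital $C^\ast$-algebra $C$, let $\mathcal T(C)$ be the open set of rows $t = (t_1,t_2)\in C^2$ for which $t^\ast t\in M_2(C)$ is invertible. Let $D$ be the free product of countably many copies of $\mathcal O_2$, with generating pairs $s^{(l)} = (s_1^{(l)},s_2^{(l)})$ for $l\in\mathbb N$. Let $D_k\subseteq D$ be the $C^\ast$-subalgebra generated by the copies with $l\geq k$.

\begin{lemma}\label{l:tower}
No path component of $\mathcal T(D)$ meets $\mathcal T(D_k)$ for every $k$.
\end{lemma}

\begin{proof}
Path components of $\mathcal T(D)$ are open. So any given one contains a pair $t$ from the $C^\ast$-algebra generated by the first $N$ copies of $\mathcal O_2$, for some $N$. Suppose that it also contains a pair $t'\in\mathcal T(D_{N+1})$.

For $r\in\mathcal T(D)$, the row $r(r^\ast r)^{-1/2}$ consists of two isometries with orthogonal ranges. Let $q(r)$ be the range projection of the first. It depends continuously on $r$, so $q(t)$ and $q(t')$ are homotopic.

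Define $\psi\colon D\to\mathcal O_2\ast C^\ast(\mathbb Z)$ by $\psi(s_i^{(l)}) = s_i$ for $l\leq N$, and $\psi(s_i^{(l)}) = us_iu^\ast$ for $l>N$. Then $\psi(q(t))\in\mathcal O_2$ and $\psi(q(t'))\in u\mathcal O_2u^\ast$ are homotopic projections, both different from $0$ and $1$. Any two projections in $\mathcal O_2$ other than $0$ and $1$ are homotopic in $\mathcal O_2$ by \cite{Cun81}. Hence $p$ and $upu^\ast$ are homotopic, contradicting Proposition \ref{p:projections}.
\end{proof}

\subsection{Proof of Theorem \ref{t:Gabe}}

By \cite[Remark 4.2]{Gab24}, a unital $\ast$-homomorphism $\phi\colon A\to B$ with $A$ separable is $\mathcal O_\infty$-stable exactly when there is a bounded sequence of rows $t = (t_1,t_2)\in B^2$ along which
\begin{equation}\label{eq:stable}
t^\ast t\to1_2, \qquad [t_i,\phi(a)]\to0 \quad (a\in A,\ i=1,2).
\end{equation}
It is strongly $\mathcal O_\infty$-stable exactly when there is a bounded, continuous path of such rows, indexed by $[0,\infty)$. The construction below uses mapping cylinders to turn a homotopy obstruction into an obstruction to the existence of isometries, as is done in \cite{BRR08}.

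\begin{proof}[Proof of Theorem \ref{t:Gabe}]
For $k\in\mathbb N$ let
\[
B_k = \{f\in C([0,1],M_2(D)) : f(0)\text{ is diagonal and }f(1)\in M_2(D_k)\},
\]
and let
\[
\widehat B = \Big\{(d,(f_k)_k)\in D\oplus\prod_kB_k : f_k(0)_{1,1} = d\text{ for all }k\Big\}.
\]
Let $p_k\in\widehat B$ be the projection whose coordinate in $B_k$ is the constant matrix unit $e_{2,2}$, and whose other coordinates are zero. These projections are mutually orthogonal, so they define a unital $\ast$-homomorphism $\phi\colon C(\widetilde{\mathbb N})\to\widehat B$ which sends the characteristic function of $\{k\}$ to $p_k$.

\emph{$\phi$ is $\mathcal O_\infty$-stable.} It suffices to find, for each $N$, two isometries in $\widehat B$ with orthogonal ranges which commute with $p_1,\dots,p_N$. For $i=1,2$, let the $D$-coordinate be $s_i^{(N)}$. For $k\leq N$, let the coordinate in $B_k$ be constant with value $s_i^{(N)}\oplus s_i^{(N)}$. This belongs to $M_2(D_k)$ and commutes with $e_{2,2}$.

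For $k>N$, consider the unitary $v = \sum_is_i^{(N)}s_i^{(k)\ast}\in D$, which satisfies $vs_i^{(k)} = s_i^{(N)}$. Choose a path of unitaries $(U_x)_{x\in[0,1]}$ in $M_2(D)$ from $v\oplus v^\ast$ to $1$, and let the coordinate in $B_k$ be
\[
x\mapsto U_x(s_i^{(k)}\oplus s_i^{(k)}).
\]
Its value at $0$ is diagonal with first entry $s_i^{(N)}$, and its value at $1$ lies in $M_2(D_k)$. This defines the two isometries.

\emph{$\phi$ is not strongly $\mathcal O_\infty$-stable.} Suppose that $(t(r))_{r\geq0}$ is a continuous path of rows in $\widehat B^2$ satisfying \eqref{eq:stable}, and let $d(r)\in D^2$ be its $D$-coordinate. For all sufficiently large $r$, the rows $d(r)$ lie in $\mathcal T(D)$, and hence in one path component $\mathcal C$.

Fix $k$. As $r\to\infty$, the coordinate of $t(r)$ in $B_k$ commutes asymptotically with $e_{2,2}$, uniformly on $[0,1]$. So the rows $a_r(x)\in D^2$ formed by its $(1,1)$-entries satisfy $a_r(x)^\ast a_r(x)\to1_2$ uniformly in $x \in [0,1]$. For large $r$, the map $x\mapsto a_r(x)$ is therefore a path in $\mathcal T(D)$ from $d(r)$ to an element of $\mathcal T(D_k)$. Thus $\mathcal C$ meets every $\mathcal T(D_k)$, contradicting Lemma \ref{l:tower}.

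Finally, let $B\subseteq\widehat B$ be the separable, unital $C^\ast$-subalgebra generated by the $p_k$ and the countably many isometries constructed above. The corestriction of $\phi$ to $B$ is $\mathcal O_\infty$-stable. It is not strongly $\mathcal O_\infty$-stable, since a path in $B$ is also a path in $\widehat B$.
\end{proof}

\begin{remark}\label{r:sharp}
Let $\phi\colon A = C(\widetilde{\mathbb N})\to B$ be the map above. In the terminology of \cite{Gab24}, let $X = \widetilde{\mathbb N}$ act tightly on $A$, and give $B$ the action induced by $\phi$, so that $\phi$ is $X$-full. By \cite[Lemma 15.3]{Gab24} there is an $X$-full $\ast$-homomorphism $\theta\colon A\to B\otimes\mathcal K$ whose image commutes with a unital copy of $\mathcal O_2$ in the multiplier algebra.

The Cuntz sum $(\phi\otimes e_{1,1})\oplus\theta$ is $X$-full, has the same class in $KK_{\mathrm{nuc}}(X)$ as $\phi\otimes e_{1,1}$, and is strongly $\mathcal O_\infty$-stable by \cite[Proposition 4.10]{Gab24}. By \cite[Lemma 2.7]{Gab24}, the map $\phi\otimes e_{1,1}$ is not strongly $\mathcal O_\infty$-stable, and strong $\mathcal O_\infty$-stability is preserved by asymptotic Murray--von Neumann equivalence. So the two maps are not equivalent. Hence \cite[Theorem F]{Gab24} fails for maps which are only assumed to be $\mathcal O_\infty$-stable.
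\end{remark}

\end{document}
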